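\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Zcal}{\mathcal{Z}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Gal}{Gal}
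\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\alg}{\mathrm{alg}}

\title[Coniveau with torsion coefficients]{Coniveau with torsion coefficients for very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the coniveau filtration with coefficients in $\Q/\Z$ for every complex abelian variety isogenous to a very general principally polarized abelian variety or to a very general Jacobian. As a consequence, we find all torsion cycles of codimension two on these varieties and show that their second Griffiths group is torsion free. We also compute the torsion of the second Griffiths group of every power of a very general curve. The proofs use degenerations in which homology classes can be moved off any given subvariety.
\end{abstract}

\maketitle

\section{Introduction}

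Let $X$ be a smooth projective complex variety. A class in $\HH^k(X,R)$ has \emph{coniveau} at least $c$ if it vanishes outside a closed algebraic subset of codimension at least $c$. Such classes form a subgroup $N^c\HH^k(X,R)$. For $R=\Q$, the generalized Hodge conjecture predicts this subgroup. For torsion coefficients Hodge theory makes no prediction, although the answer governs torsion in Chow groups: Merkurjev and Suslin \cite{MS} identified $\CH^2(X)_{\tors}$ with $N^1\HH^3(X,\Q/\Z)$. Their work implies that the $m$-torsion of the Griffiths group $\Griff^2(X)$ is finite for each $m$. Schreieder showed that this fails in codimension three \cite{Schreieder}. Whether the whole torsion subgroup of $\Griff^2(X)$ is always finite is not known.

Bloch and Esnault \cite{BE} bounded $N^1\HH^k(X,\Z/p)$ from above by means of ordinary reduction at $p$. Schoen \cite{Schoen}, Rosenschon and Srinivas \cite{RS} and Totaro \cite{Totaro} combined their theorem with monodromy arguments to control $N^1\HH^3$ of certain abelian threefolds, and deduced that Chow groups modulo $p$ can be infinite. Farb, Kisin and Wolfson \cite{FKW} removed the ordinarity assumption for large $p$. These results concern the first step of the filtration.

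In this paper we compute every step, in every degree and at every prime, for very general abelian varieties and Jacobians of any dimension. We call a curve or a principally polarized abelian variety \emph{generic} if its moduli point lies in no proper closed subvariety defined over $\Qbar$.

In the first two theorems, $A$ is isogenous to a generic principally polarized abelian variety or to the Jacobian of a generic curve. This includes very general abelian varieties of every polarization type. We let $\Theta$ be an ample divisor on $A$ whose class $\theta$ is proportional to the principal polarization.

\begin{thm}[Theorem \ref{thm coniveau}]\label{intro1}
For all $c$ and $k$ we have
\begin{align*}
N^c\HH^k(A,\Q/\Z)=\theta^c\cup \HH^{k-2c}(A,\Q/\Z).
\end{align*}
\end{thm}

We also determine $N^1\HH^k(A,\Z/m)$ for every $m$. For cycles we obtain the following.

\begin{thm}[Theorem \ref{thm cycles}]
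Every torsion element of $\CH^2(A)$ has the form $\Theta\cdot L$ for a torsion line bundle $L$, and $\Griff^2(A)$ is torsion free. In any codimension $c$, every torsion cycle has the same Abel--Jacobi invariant as $\Theta^{c-1}\cdot L$ for some torsion line bundle $L$.
\end{thm}

The method also gives the exact answer in cases where torsion is present.

\begin{thm}[Theorem \ref{thm powers}]
Let $C$ be a generic curve of genus $g\geq 1$. Then
\begin{align*}
\Griff^2(C^n)_{\tors}\cong
\begin{cases}
(\Z/2)^{\binom n3} & \text{if } g\leq 2,\\
0 & \text{if } g\geq 3.
\end{cases}
\end{align*}
\end{thm}

We do not settle the finiteness question for arbitrary $X$, nor for arbitrary abelian varieties.

The idea of detecting cohomology classes at the generic point by degenerating to a torus goes back at least to Gabber \cite[Appendix]{CT}. To reach coniveau $c$, we degenerate $A$ to an extension of a torus by an abelian variety of dimension $c-1$. All homology of such a group can be moved off any subvariety of codimension $c$. We then show that the resulting cycles generate a \emph{saturated} sublattice of $\HH_k(A,\Z)$. This is why no prime has to be excluded.

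The paper is organized as follows. Section \ref{sect families} treats coniveau in families, and Section \ref{sect movable} constructs the movable cycles. Section \ref{sect lattices} contains two results on lattices. We prove Theorem \ref{intro1} in Section \ref{sect abelian} and apply it to cycles in Section \ref{sect cycles}. Section \ref{sect powers} deals with powers of curves. Section \ref{sect questions} collects some questions.

\section*{Notations and conventions}

Varieties are over $\C$ unless we say otherwise. We use singular homology and cohomology, identify the latter with \'etale cohomology for finite coefficients, and omit Tate twists. The Griffiths group $\Griff^c(X)$ is the group of homologically trivial cycles of codimension $c$ modulo algebraic equivalence. A complex point of a variety defined over $\Qbar$ is \emph{generic} if it lies in no proper closed $\Qbar$-subvariety. A subgroup of a lattice is \emph{saturated} if the quotient is torsion free.

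\section{Coniveau in families}\label{sect families}

In this section, $f\colon\Xcal\to B$ is a smooth projective morphism with connected fibers and $B$ is smooth, connected and quasi-projective. Everything is defined over $\Qbar$. We fix $c$, $k$ and $m$.

\subsection{Spreading out}

The following lemma is standard.

\begin{lem}\label{lem spread}
There are a local subsystem $\Ncal\subset R^kf_*\Z/m$, a dense open $B^\circ\subset B$ and a closed subset $\Zcal\subset f^{-1}(B^\circ)$ such that:
\begin{enumerate}
\item $\Ncal_b=N^c\HH^k(X_b,\Z/m)$ for every generic $b\in B$.
\item For $t\in B^\circ$, the fiber $Z_t$ has codimension at least $c$ in $X_t$, and $\Ncal_t$ vanishes on $X_t\setminus Z_t$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K=\Qbar(B)$ and let $X_K$ be the generic fiber. The group $N^c\HH^k(X_{\overline K},\Z/m)$ is stable under $\Gal(\overline K/K)$, which surjects onto the \'etale fundamental group of $B$. It therefore defines a local subsystem $\Ncal$.

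Coniveau does not change under an extension $\overline K\subset\C$. Indeed, a closed subset of $X_\C$, and the vanishing of a class on its complement, descend to a finitely generated $\overline K$-algebra, and we may specialize to a general $\overline K$-point. This gives (1).

The group $N^c\HH^k(X_{\overline K},\Z/m)$ is finite, so it vanishes outside a single closed subset of codimension at least $c$. Adding its conjugates, we may assume that this subset is defined over $K$. Let $\Zcal$ be its closure. Over some nonempty \'etale $B_1\to B$, the system $\Ncal$ is constant and its sections come from classes on $\Xcal\times_BB_1$ that vanish outside the preimage of $\Zcal$. Take for $B^\circ$ a dense open subset of the image of $B_1$ over which the fibers of $\Zcal$ have codimension at least $c$.
\end{proof}

\subsection{Transport of cycles}

\begin{defn}
A \emph{degeneration} of $f$ consists of a smooth curve $T$, a point $0\in T$, a morphism $T\setminus 0\to B^\circ$, and a smooth separated morphism of finite type $\Gcal\to T$ that extends the pullback of $\Xcal$. Its special fiber $G_0$ need not be proper.
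\end{defn}

As $\Gcal\to T$ is a submersion, any compact subset of $G_0$ can be flowed into the nearby fibers, uniquely up to homotopy. The homology of $G_0$ is finitely generated. We thus obtain maps
\begin{align*}
\tau_t\colon \HH_k(G_0,\Z)\to\HH_k(X_t,\Z)
\end{align*}
for $t$ in a small punctured disc. They are compatible with parallel transport in this punctured disc.

\begin{lem}\label{lem transport}
Given a degeneration, there is a closed $Z_0\subset G_0$ of codimension at least $c$ such that $\Ncal_t$ pairs to zero with $\tau_t\gamma$ for every $k$-cycle $\gamma$ in $G_0\setminus Z_0$. This holds for cycles with coefficients in $\Z$ or in $\Z/m$.
\end{lem}

\begin{proof}
Take the closure in $\Gcal$ of the pullback of $\Zcal$, and let $Z_0$ be its special fiber. No component of the closure lies in $G_0$, so $Z_0$ has codimension at least $c$. The cycle $\gamma$ has compact support, so its transport misses $Z_t$ for all sufficiently small $t$. The pairing vanishes for those $t$, and hence on the whole punctured disc.
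\end{proof}

\begin{lem}\label{lem special}
We have $\Ncal_s\subset N^c\HH^k(X_s,\Z/m)$ for every $s\in B$.
\end{lem}

\begin{proof}
Choose $T\to B$ with $0\mapsto s$ and $T\setminus 0\to B^\circ$, and let $\Gcal=\Xcal\times_BT$. By Lemma \ref{lem transport}, $\Ncal_s$ pairs to zero with $\HH_k(X_s\setminus Z_0,\Z/m)$. Hence it vanishes on $X_s\setminus Z_0$.
\end{proof}

\section{Movable cycles}\label{sect movable}

\begin{defn}
A smooth variety $G$ is \emph{$c$-movable} if $\HH_*(G\setminus Z,\Z)\to\HH_*(G,\Z)$ is surjective for every closed $Z\subset G$ of codimension at least $c$.
\end{defn}

By Lemma \ref{lem transport}, if the special fiber of a degeneration is $c$-movable, then $\Ncal_t$ annihilates the whole image of $\tau_t$.

Our examples come from the fact that an amoeba has nonempty complement \cite[Chapter 6]{GKZ}. Explicitly, let $P$ be a nonzero Laurent polynomial in $z_1,\dots,z_r$, and let $w\in\R_{>0}^r$ have $\Q$-linearly independent entries. For small $\varepsilon>0$, one monomial of $P$ dominates the sum of the others on the compact torus
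\begin{align}\label{eq torus}
\{\,|z_1|=\varepsilon^{w_1},\ \dots,\ |z_r|=\varepsilon^{w_r}\,\}.
\end{align}
So $P$ has no zero on this torus.

\begin{lem}\label{lem group}
Let $G$ be a connected commutative algebraic group containing an abelian variety $A'$ of dimension less than $c$, with $G/A'\cong\G_m^r$. Then $G$ is $c$-movable.
\end{lem}

\begin{proof}
A closed subset $Z$ of codimension at least $c$ has dimension less than $r$. Its image in $\G_m^r$ lies in a hypersurface, and so misses a torus \eqref{eq torus}. The map $G\to\G_m^r$ is a fiber bundle. Hence the preimage of that torus carries all the homology of $G$.
\end{proof}

\begin{lem}\label{lem lines}
Let $U$ be the complement of a finite set in $\mathbb A^1$. Then $U^n$ is $1$-movable.
\end{lem}

\begin{proof}
The homology of $U^n$ is generated by products of points and small loops around punctures. Suppose that the first $r$ factors are loops around $s_1,\dots,s_r$. Let $P\neq 0$ be a polynomial vanishing on $Z$. Choose the remaining $n-r$ points so that $P$ stays nonzero as a polynomial in the first $r$ variables. Now use \eqref{eq torus} in the coordinates $z_i-s_i$.
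\end{proof}

\section{Two results on lattices}\label{sect lattices}

In this section, $\Lambda$ is a lattice of rank $2g$ with a nondegenerate integral alternating form $\theta$. We choose a basis $e_1,f_1,\dots,e_g,f_g$ such that the planes $\Lambda_i=\langle e_i,f_i\rangle$ are mutually orthogonal and the numbers $d_i=\theta(e_i,f_i)$ satisfy $d_1\mid d_2\mid\dots\mid d_g$.

\subsection{Exterior powers}

Let $\partial\colon\bigwedge^k\Lambda\to\bigwedge^{k-2}\Lambda$ be contraction with $\theta$. For $c\geq 1$, let $S_c\subset\bigwedge^*\Lambda$ be the subgroup generated by all $x_1\wedge\dots\wedge x_k$ such that $\theta$ has rank less than $2c$ on the span of the $x_i$.

\begin{prop}\label{prop saturated}
We have $S_c=\ker\partial^c$.
\end{prop}

The proof adapts the standard bases of Specht modules for two-row partitions \cite{James}, using the bracket matching of Greene and Kleitman \cite{GK}.

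\begin{proof}
The form $\theta^c$ vanishes on a subspace where $\theta$ has rank less than $2c$. This gives $S_c\subset\ker\partial^c$.

Write $\omega_i=e_i\wedge f_i$ and $\omega_M=\prod_{i\in M}\omega_i$. Fix $J\subset\{1,\dots,g\}$, and let $v$ be a wedge product containing exactly one of $e_i,f_i$ for each $i\notin J$. The elements $v\wedge\omega_M$ with $M\subset J$ span a $\partial$-stable subgroup $E$. Since $\bigwedge^*\Lambda$ is a direct sum of such subgroups, it suffices to show $E\cap\ker\partial^c\subset S_c$.

Given $M\subset J$, read $J$ in increasing order. Write an opening bracket for each element outside $M$ and a closing bracket for each element of $M$. Matching brackets in the usual way gives disjoint pairs $a<b$ with $a\notin M$ and $b\in M$. Let $U(M)$ be the set of unmatched elements of $M$, and put
\begin{align*}
w_M=v\wedge\omega_{U(M)}\wedge\prod_{(a,b)}\Big(\omega_b-\frac{d_b}{d_a}\,\omega_a\Big).
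\end{align*}
This equals $v\wedge\omega_M$ plus an integral combination of terms $v\wedge\omega_{M'}$, where $|M'|=|M|$ and the elements of $M'$ have smaller sum. So the $w_M$ form a $\Z$-basis of $E$.

We claim that $w_M\in S_c$ if $|U(M)|<c$. For a matched pair put $n=d_b/d_a$. Then
\begin{align*}
\omega_b-n\omega_a=(e_b+ne_a)\wedge(f_b-f_a)+e_b\wedge f_a-n\,e_a\wedge f_b.
\end{align*}
Each of the three terms spans an isotropic plane in $\Lambda_a\oplus\Lambda_b$. Expanding $w_M$ accordingly writes it as an integral combination of decomposable vectors on whose spans $\theta$ has rank $2|U(M)|$. This proves the claim.

It remains to compare ranks. Put $N=|J|$ and consider the part of $E$ with $|M|=j$. Over $\Q$, after dividing $\omega_i$ by $d_i$, the map $\partial$ on $E$ is the lowering operator of $\mathfrak{sl}_2$ on $(\Q^2)^{\otimes N}$. Its powers have maximal rank between weight spaces. So the kernel of $\partial^c$ on this part has rank
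\begin{align}\label{eq rank}
\max\Big\{0,\ \binom Nj-\binom N{j-c}\Big\}.
\end{align}
View $M$ as a path from height $0$, with a step up for an opening bracket and a step down for a closing one. Its minimal height is $-|U(M)|$. If $N-2j>-c$, the reflection principle shows that exactly $\binom N{j-c}$ of these paths reach height $-c$. If $N-2j\leq -c$, all of them do, and $\binom Nj\leq\binom N{j-c}$. In both cases \eqref{eq rank} is the number of $M$ with $|U(M)|<c$.

The corresponding $w_M$ are part of a basis of $E$. They therefore span a saturated subgroup of full rank in $E\cap\ker\partial^c$, which must be the whole group.
\end{proof}

\subsection{The third tensor power}

Now assume that all $d_i=1$. Let $S\subset\Lambda^{\otimes3}$ be generated by the tensors $a\otimes b\otimes c$ with $a,b,c$ pairwise orthogonal. Let $\kappa\colon\Lambda^{\otimes3}\to\Lambda^{\oplus3}$ be given by the three contractions with $\theta$. Clearly $S\subset\ker\kappa$.

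\begin{prop}\label{prop tensor}
The group $\ker\kappa/S$ is trivial for $g\geq3$ and has order at most $2$ for $g\leq2$.
\end{prop}

\begin{proof}
We omit tensor signs. For $g=1$, the kernel of $\kappa$ consists of the symmetric tensors. It has the basis $eee$, $fff$, $\rho=eef+efe+fee$ and $\rho'=ffe+fef+eff$. The cubes of $e$, $f$ and $e\pm f$ show that $S$ contains $eee$, $fff$ and $\rho\pm\rho'$. These span a subgroup of index $2$.

Let $g\geq2$. A monomial in the basis vectors that contains no pair $e_i,f_i$ lies in $S$. Let $x\in\Lambda_l$ be a basis vector. For distinct $i,j\neq l$, the elements
\begin{align*}
x\,(e_i+f_i)(e_i+f_i)\quad\text{and}\quad x\,(e_i+e_j)(f_i-f_j)
\end{align*}
lie in $S$. Hence $xe_if_i\equiv-xf_ie_i$ modulo $S$, and this class does not depend on $i\neq l$. The same holds with $x$ in the other two positions.

Choose one such monomial for each $x$ and each position, and let $Y$ be their span. Then $\kappa$ maps $Y$ isomorphically onto $\Lambda^{\oplus3}$, so
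\begin{align*}
\ker\kappa/S\cong Q:=\Lambda^{\otimes3}/(S+Y).
\end{align*}
Every monomial involving more than one plane $\Lambda_i$ vanishes in $Q$. Thus, writing $a_i$ for the component of $a$ in $\Lambda_i$, each pairwise orthogonal triple gives a relation
\begin{align}\label{eq relation}
\sum_i a_ib_ic_i=0\quad\text{in }Q.
\end{align}

For $g\geq3$ take distinct $l,i,j$ and apply \eqref{eq relation} to $(e_l+e_i,\ e_l+e_j,\ f_l-f_i-f_j)$. This gives $e_le_lf_l=0$. Permuting the factors and replacing $(e_l,f_l)$ by $(f_l,-e_l)$ shows that $Q=0$.

For $g=2$, let $(x_i,y_i)$ be any symplectic basis of $\Lambda_i$. Apply \eqref{eq relation} to $a=b=x_1\pm x_2$ and $c=y_1\mp y_2$. We get $x_1x_1y_1=\pm x_2x_2y_2$ for both signs. So the class of $xxy$ is the same for all symplectic bases $(x,y)$ of either plane, and it is killed by $2$. Call it $z_3$, and define $z_2=xyx$ and $z_1=yxx$ in the same way. These three elements generate $Q$. Comparing $xxy$ for the bases $(e_1+f_1,f_1)$ and $(e_1,f_1)$ gives $e_1f_1f_1+f_1e_1f_1=0$, that is, $z_1=z_2$. By symmetry $z_2=z_3$.
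\end{proof}

\section{Abelian varieties}\label{sect abelian}

For $g\geq2$, let $\overline B_g$ be the Hilbert scheme of tricanonically embedded stable curves of genus $g$. It is smooth and irreducible \cite{DM}. Let $\overline B_1$ be the space of plane cubics with at most one node and no other singularity. Write $B_g\subset\overline B_g$ for the locus of smooth curves. Every generic curve is the fiber over a generic point of $B_g$. The monodromy group of $B_g$ on the first homology is $\mathrm{Sp}_{2g}(\Z)$. This group acts transitively on the rational isotropic subspaces of any given dimension.

Let $A$, $\Theta$ and $\theta$ be as in the introduction. Put $g=\dim A$ and $\Lambda=\HH_1(A,\Z)$, so that $\HH^k(A,R)=\Hom(\bigwedge^k\Lambda,R)$.

\begin{prop}\label{prop vanish}
Let $1\leq c\leq g$. Every $\alpha\in N^c\HH^k(A,\Z/m)$ vanishes on $S_c\cap\bigwedge^k\Lambda$.
\end{prop}

\begin{proof}
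Put $r=g-c+1$. Suppose that $\theta$ has rank $2u<2c$ on a subspace $W\subset\Lambda_\Q$. Write $W$ as the sum of its radical and a symplectic subspace $W_0$. The radical lies in a Lagrangian subspace of $W_0^\perp$, which has dimension $g-u\geq r$. Hence $W\subset I^\perp$ for an isotropic $I$ of dimension $r$. So it suffices to show that $\alpha$ vanishes on $\bigwedge^k(I^\perp\cap\Lambda)$ for every such $I$.

\emph{Jacobians.} Suppose that $A$ is the quotient of the Jacobian $J(C_b)$ by a finite subgroup, with $b\in B_g$ generic. This subgroup spreads out over a connected finite \'etale cover $B\to B_g$, defined over $\Qbar$. We obtain an abelian scheme $\Acal\to B$ with fiber $A$ at a generic point $b'$ over $b$. Apply Lemma \ref{lem spread} to it. After shrinking, $B^\circ$ is the preimage of a dense open $B_g^\circ\subset B_g$.

Let $C_0$ be an irreducible rational curve with $r$ nodes, attached at one point to a smooth curve $D$ of genus $c-1$. For $c=1$ we omit $D$. Then
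\begin{align*}
\Pic^0(C_0)=\G_m^r\times J(D).
\end{align*}
Choose a pointed smooth curve $(T_1,0)$ and a map $T_1\to\overline B_g$ sending $0$ to $C_0$ and all other points into $B_g^\circ$. Let $t\neq0$ be close to $0$. The vanishing cycles $\delta_1,\dots,\delta_r$ of the nonseparating nodes form a basis of an isotropic subspace $I_t\subset\HH_1(C_t,\Q)$. The local monodromy is $x\mapsto x+\sum n_i\langle x,\delta_i\rangle\delta_i$ with all $n_i\neq0$. The invariants of each of its positive powers are therefore $I_t^\perp$.

Choose a path in $B_g$ from $t$ to $b$ that carries $I_t$ to $I$. Lift it to a path in $B$ that ends at $b'$, and let $t'$ be its starting point. Let $T$ be the normalization of $T_1$ in the component of $(T_1\setminus0)\times_{B_g}B$ containing $t'$. Then $t'$ lies in a small punctured disc around a point of $T$ over $0$. We call this point $0$ as well, and delete the other points over $0$.

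The pullback of $\Acal$ to $T\setminus0$ is isogenous to the relative Jacobian. Let $\Gcal\to T$ be the identity component of its N\'eron model. By \cite[Sections 7.3 and 9.2]{BLR}, it is semi-abelian, and $G_0$ is a quotient of $\G_m^r\times J(D)$ by a finite group. So $G_0$ is $c$-movable by Lemma \ref{lem group}.

We now compute the image of $\tau=\tau_{t'}$. The kernel of $\exp\colon\Lie\Gcal\to\Gcal$ is separated and locally biholomorphic to $T$, and its fibers are the groups $\HH_1(G_s,\Z)$. In degree one, $\tau$ extends an element of $\HH_1(G_0,\Z)$ to a section $x$ of this kernel over a disc. Hence $\tau$ is injective and its image is monodromy invariant.

The image is also saturated. Indeed, suppose that $x(t')$ is divisible by $n$. Then $\exp(x/n)$ is an $n$-torsion section of $\Gcal$ that vanishes at $t'$. Since $\Gcal[n]$ is \'etale and separated over $T$, this section vanishes on the whole disc. So $x(0)$ is divisible by $n$.

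As $\HH_1(G_0,\Z)$ has rank $2g-r$, its image is the full lattice in $I_t^\perp$. The homology of $G_0$ is generated by Pontryagin products of loops. So in degree $k$ the image of $\tau$ is the $k$-th exterior power of this lattice. It is annihilated by $\Ncal_{t'}$, by Lemma \ref{lem transport}. Following the chosen path, we see that $\alpha\in\Ncal_{b'}$ annihilates $\bigwedge^k(I^\perp\cap\Lambda)$.

\emph{Generic abelian varieties.} Suppose that $A$ is a quotient of a generic principally polarized abelian variety. As before, spread it out over a connected finite \'etale cover $B$ of a fine moduli space with level structure. Some fiber $A_s$ is a quotient of the Jacobian of a generic curve. By Lemma \ref{lem special} and the first case, $\Ncal_s$ annihilates $S_c$. Both $\Ncal$ and $S_c$ are local systems on $B$, so the same holds for every fiber.
\end{proof}

Write $L^{c,k}$ for the saturation of $\theta^c\cup\HH^{k-2c}(A,\Z)$ in $\HH^k(A,\Z)$.

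\begin{thm}\label{thm coniveau}
For all $c,k\geq0$ and $m\geq1$ we have
\begin{align*}
N^c\HH^k(A,\Q/\Z)&=\theta^c\cup\HH^{k-2c}(A,\Q/\Z),\\
N^c\HH^k(A,\Z/m)&\subset L^{c,k}\otimes\Z/m.
\end{align*}
For $c=1$ the inclusion is an equality.
\end{thm}

\begin{proof}
The cases $c=0$ and $c>g$ are trivial. Otherwise, by Propositions \ref{prop saturated} and \ref{prop vanish}, a class $\alpha\in N^c\HH^k(A,\Z/m)$ factors through the free abelian group $\bigwedge^k\Lambda/\ker\partial^c$. Cup product with $\theta$ is the transpose of $\partial$, so the dual of this group is $L^{c,k}$. This proves the inclusion.

Varieties have the homotopy type of finite complexes. So every $\alpha\in N^c\HH^k(A,\Q/\Z)$ comes from $N^c\HH^k(A,\Z/m)$ for some $m$. It thus factors through the image of $\partial^c$ in $\bigwedge^{k-2c}\Lambda$. As $\Q/\Z$ is injective, we get $\alpha=\theta^c\cup\beta$ for some $\beta$. Conversely, $\theta^c$ is the class of a cycle of codimension $c$, so each such product has coniveau at least $c$.

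Finally, Colliot-Th\'el\`ene and Voisin deduced from the Bloch--Kato conjecture that $\varinjlim_U\HH^k(U,\Z)$ is torsion free, where $U$ runs over the dense open subsets of a variety \cite[Th\'eor\`eme 3.1]{CTV}. Hence $L^{1,k}\subset N^1\HH^k(A,\Z)$. This gives equality for $c=1$.
\end{proof}

In particular, for $k\leq g$ the image of $\HH^k(A,\Z/m)$ in the Galois cohomology of $\C(A)$ is free over $\Z/m$ of rank $\binom{2g}{k}-\binom{2g}{k-2}$.

\begin{rem}\label{rem strict}
For $c\geq2$ the inclusion can be strict. Engel, de Gaay Fortman and Schreieder proved that every curve class on a very general principally polarized abelian variety of dimension $g\geq4$ is an even multiple of $\theta^{g-1}/(g-1)!$ \cite{EGS}. So $N^{g-1}\HH^{2g-2}(A,\Z/2)=0$ in that case.
\end{rem}

\section{Torsion cycles}\label{sect cycles}

Let $X$ be smooth and projective with torsion free integral cohomology. Torsion cycles on $X$ are then homologically trivial, and the Abel--Jacobi map restricts to
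\begin{align*}
\AJ\colon\CH^c(X)_{\tors}\to\HH^{2c-1}(X,\Q/\Z).
\end{align*}
This is Bloch's map \cite{Bloch}. We use the following facts.
\begin{enumerate}
\item Its image lies in $N^{c-1}\HH^{2c-1}(X,\Q/\Z)$, by Bloch's construction.
\item For $c=1$ it is bijective. For $c=2$ it is an isomorphism onto $N^1\HH^3(X,\Q/\Z)$ \cite[Section 18]{MS}.
\item For a cycle $W$ and a torsion line bundle $L$ we have $\AJ(W\cdot L)=[W]\cup\AJ(L)$.
\end{enumerate}
The group $\CH^c(X)_{\alg}$ of algebraically trivial cycles is divisible. Every torsion element of $\Griff^c(X)$ therefore lifts to a torsion cycle, and
\begin{align}\label{eq griff}
\Griff^c(X)_{\tors}=\CH^c(X)_{\tors}\big/(\CH^c(X)_{\alg})_{\tors}.
\end{align}

\begin{thm}\label{thm cycles}
Let $A$ be as in Section \ref{sect abelian} and let $Z\in\CH^c(A)$ be torsion, with $c\geq1$. There is a torsion line bundle $L$ such that $\AJ(Z)=\AJ(\Theta^{c-1}\cdot L)$. For $c=2$ we have $Z=\Theta\cdot L$. The group $\Griff^2(A)$ is torsion free.
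\end{thm}

\begin{proof}
By (1) and Theorem \ref{thm coniveau}, we have $\AJ(Z)=\theta^{c-1}\cup\beta$ with $\beta\in\HH^1(A,\Q/\Z)$. Write $\beta=\AJ(L)$ and use (3). For $c=2$ the map $\AJ$ is injective, so $Z=\Theta\cdot L$. This cycle is algebraically trivial because $L\in\Pic^0(A)$. The last claim follows from \eqref{eq griff}.
\end{proof}

\section{Powers of curves}\label{sect powers}

Let $C$ be a smooth projective curve of genus $g\geq1$ and let $\Lambda=\HH_1(C,\Z)$, with its intersection form. We view the K\"unneth component $\HH^1\otimes\HH^1\otimes\HH^1$ of $\HH^3(C^3,R)$ as $\Hom(\Lambda^{\otimes3},R)$.

We first construct the class that accounts for the exceptions in genus one and two. It should be compared with the half-integral harmonic volume of hyperelliptic curves \cite{Harris}, and with the modified diagonal, which is torsion for such curves \cite{GrS}.

\begin{lem}\label{lem hyperelliptic}
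Let $C$ be given by $y^2=P(x)=\prod_{i=1}^{2g+1}(x-s_i)$. Let $\chi_i\in\HH^1(C,\Z/2)$ be the class of the \'etale double cover obtained by adjoining $\sqrt{x-s_i}$. Then
\begin{align*}
\eta=\sum_i\chi_i\otimes\chi_i\otimes\chi_i
\end{align*}
lies in $N^1\HH^3(C^3,\Z/2)$ and does not vanish on $\ker\kappa$.
\end{lem}

\begin{proof}
Let $F=\C(C^3)$ and let $x_1,x_2,x_3\in F$ be the three copies of $x$. Consider
\begin{align*}
\{P(T),\,T-x_1,\,T-x_2,\,T-x_3\}\in K_4^M(F(T))/2.
\end{align*}
Its residue at $T=s_i$ is $\{x_1-s_i,x_2-s_i,x_3-s_i\}$, since $-1$ is a square. Its residue at $T=x_j$ vanishes, since $P(x_j)$ is a square. In $F((1/T))$ each entry is $T$ times a square, and $\{T,T\}=\{T,-1\}=0$ modulo $2$. So the residue at infinity vanishes too. By Weil reciprocity \cite[Section 7.4]{GiS} the residues sum to zero. Hence $\eta$ vanishes in $\HH^3(F,\Z/2)$.

Let $e,f\in\Lambda$ be lifts of simple loops in the $x$-line that enclose exactly $\{s_1,s_2\}$ and $\{s_2,s_3\}$. Then $\sum_i\chi_i(e)\chi_i(f)=1$. The symmetric tensor $eef+efe+fee$ lies in $\ker\kappa$, and $\eta$ takes the value $3=1$ on it.
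\end{proof}

\begin{thm}\label{thm powers}
Let $C$ be generic. Then $\Griff^2(C^n)$ is torsion free if $g\geq3$. If $g\leq2$, its torsion subgroup is $(\Z/2)^{\binom n3}$.
\end{thm}

\begin{proof}
Put $X=C^n$ and $N=N^1\HH^3(X,\Q/\Z)$. The group $\HH^3(X,\Q/\Z)$ is the sum of K\"unneth components of type $\HH^2\otimes\HH^1$ and of $\binom n3$ copies of $\Hom(\Lambda^{\otimes3},\Q/\Z)$.

Let $D$ be the subgroup of classes whose components of the second type all vanish on $\ker\kappa$. It is divisible, as $\ker\kappa$ is saturated. Since $\Q/\Z$ is injective, a form that vanishes on $\ker\kappa$ factors through $\kappa$. The intersection form is, up to sign, the middle K\"unneth component of the diagonal of $C\times C$, which is a divisor class. So every element of $D$ is a sum of products of divisor classes with elements of $\HH^1(X,\Q/\Z)$. Hence
\begin{align}\label{eq chain}
D\subset\AJ\big((\CH^2(X)_{\alg})_{\tors}\big)\subset N.
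\end{align}

Apply Lemma \ref{lem spread}, with $c=1$, to the $n$-th fiber power of the universal curve over $B_g$. Choose $T\to\overline B_g$ sending $0$ to an irreducible rational curve with $g$ nodes and $T\setminus0$ into $B^\circ$. Let $\Gcal\to T$ be the $n$-th fiber power of the smooth locus of the resulting family. Its special fiber is $U^n$, where $U$ is $\mathbb P^1$ minus $2g$ points. It is $1$-movable by Lemma \ref{lem lines}.

Loops around the punctures are transported to the vanishing cycles, which generate a saturated Lagrangian sublattice. By monodromy we obtain every saturated Lagrangian sublattice of $\Lambda$, and any three pairwise orthogonal vectors lie in one of these. Lemma \ref{lem transport}, applied for all $m$, now shows that the components of the second type of any class in $N$ vanish on $S$. Restriction to $\ker\kappa$ thus gives an injection
\begin{align*}
N/D\hookrightarrow\Hom(\ker\kappa/S,\Q/\Z)^{\binom n3}.
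\end{align*}
By Proposition \ref{prop tensor}, the target is zero for $g\geq3$, and each factor has order at most $2$ for $g\leq2$. In the latter case $C$ has an equation as in Lemma \ref{lem hyperelliptic}. The pullbacks of $\eta$ along the $\binom n3$ projections $X\to C^3$ then show that $N/D\cong(\Z/2)^{\binom n3}$.

The middle group in \eqref{eq chain} is divisible, because the torsion subgroup of a divisible group is divisible. As $N/D$ is finite, that group equals $D$. Now \eqref{eq griff} and the theorem of Merkurjev and Suslin give $\Griff^2(X)_{\tors}\cong N/D$.
\end{proof}

\section{Open questions}\label{sect questions}

Our arguments need degenerations, so they say nothing about rigid varieties.

\begin{question}
Is $\Griff^2(X)_{\tors}$ finite for every smooth projective complex variety $X$?
\end{question}

With finite coefficients and $c\geq2$, Theorem \ref{thm coniveau} gives only an upper bound, and Remark \ref{rem strict} shows that it is not always attained.

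\begin{question}
What is $N^c\HH^k(A,\Z/m)$ for a generic principally polarized abelian variety and $c\geq2$?
\end{question}

Lemma \ref{lem hyperelliptic} holds in every genus. The upper bound in Theorem \ref{thm powers}, however, uses that the monodromy group is all of $\mathrm{Sp}_{2g}(\Z)$.

\begin{question}
Is $\Griff^2(C^3)_{\tors}\cong\Z/2$ for a very general hyperelliptic curve $C$ of any genus?
\end{question}

\end{document}
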